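\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Definition}{Definition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Remark}{Remark}
\newtheorem{Assumption}{A}

\begin{document}

\title{Unique continuation and dead cores for fully nonlinear equations and free transmission problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We ask when the zero set of a solution to a fully nonlinear free transmission problem is an interface. If both operators are close to the Laplacian, and tangent to it at the origin with a square-Dini modulus, we prove strong unique continuation and partial regularity of the free boundary. The exponent two is sharp in every dimension $d\geq3$, already for a single operator: we construct a uniformly elliptic $F\in C^1$ and a smooth nonzero solution to $F(D^2u)=0$ that vanishes in a half-ball. For $d\geq6$ we obtain such a solution for a Bellman equation with constant coefficients. Thus unique continuation fails for fully nonlinear uniformly elliptic equations, even for convex, positively homogeneous ones.
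\end{abstract}

\section{Introduction}\label{sec_intro}

We study the zero set of the solutions to
\begin{equation}\label{eq_main}
F_1(D^2u)\mathbf 1_{\{u>0\}}+F_2(D^2u)\mathbf 1_{\{u<0\}}=0\quad\mbox{in}\quad\Omega^+(u)\cup\Omega^-(u).
\end{equation}
Here $\Omega\subset\R^d$ is a domain, $\Omega^\pm(u):=\{x\in\Omega:\pm u(x)>0\}$, and $F_1,F_2$ are uniformly elliptic operators on the space $S(d)$ of symmetric matrices, with $F_1(0)=F_2(0)=0$.

Pimentel and \'Swi\k{e}ch \cite{PS} solved the Dirichlet problem for \eqref{eq_main}, with a right-hand side in $L^p$, and obtained strong solutions when both operators are near a convex one. The model is meant to describe two phases meeting along an interface. However, the equation is silent on $\{u=0\}$, and a priori this set may contain a ball. In that case we speak of a \emph{dead core}. With a general right-hand side every closed set is a zero set, which is why we consider the homogeneous equation. We give a condition that excludes dead cores and leads to regularity of the free boundary, and we show that dead cores do occur without it.

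Earlier work on the free boundary concerns other regimes. Pimentel and Santos \cite{PSa} take the right-hand side equal to one, which provides non-degeneracy. For related problems with two linear operators in divergence form, see \cite{AM,KLS}, the planar theory in \cite{CDS}, and the singular examples in \cite{FR}.

Already for $F_1=F_2=F$, the absence of dead cores is the problem of unique continuation for
\begin{equation}\label{eq_single}
F(D^2u)=0.
\end{equation}
In the plane it holds for strong solutions, by the linear theory of Bers and Nirenberg \cite{BN}. In any dimension, Armstrong and Silvestre \cite{AS} proved strong unique continuation when $F$ is $C^{1,1}$ near the origin; a parabolic version appeared recently \cite{Par}. They point out that their theorem leaves out the Bellman--Isaacs equations, and that the property is unknown even for the Pucci equations. To our knowledge, no uniformly elliptic equation \eqref{eq_single} was known to have a nonzero solution vanishing in an open set.

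Our first result is positive. It assumes $|F_i(M)+\tr M|\leq\omega(|M|)|M|$, where $\omega\leq\sigma$ and $\int_0^1\omega(r)^2\,dr/r<\infty$; see Section \ref{sec_prelim}. No differentiability is required away from $M=0$. We write $\Sigma(u):=\{u=|Du|=0\}$.

\begin{Theorem}[Regularity of the free boundary]\label{thm_reg}
Let $d\geq2$ and $\kappa\in(0,1)$. There is $\sigma_0=\sigma_0(d,\kappa)>0$ with the following property. Suppose \emph{(A\ref{a_ell})--(A\ref{a_dini})} hold with $\sigma\leq\sigma_0$, and let $u\not\equiv0$ be a strong solution to \eqref{eq_main}. Then $u$ does not vanish to infinite order at any point, and
\[
\{u=0\}=\Omega\cap\partial\Omega^+(u)=\Omega\cap\partial\Omega^-(u).
\]
This set is a $C^{1,1/2}$ hypersurface outside the relatively closed set $\Sigma(u)$, and $\mathcal H^{d-2+\kappa}(\Sigma(u))=0$.
\end{Theorem}

For a single operator no smallness is needed. The next result covers, in particular, all operators of class $C^{1,\alpha}$.

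\begin{Corollary}\label{cor_single}
Let $F$ be uniformly elliptic, with $F(0)=0$ and $DF$ uniformly continuous. Suppose $\omega(r):=\sup_{|M|\leq r}|DF(M)-DF(0)|$ satisfies \emph{(A\ref{a_dini})}. If a viscosity solution to \eqref{eq_single} in a domain vanishes to infinite order at a point, then it vanishes identically.
\end{Corollary}

The second result shows that the exponent two cannot be increased.

\begin{Theorem}[Existence of dead cores]\label{thm_core}
Let $d\geq3$ and $\sigma\in(0,1)$. There exist $F\in C^1(S(d))\cap C^\infty(S(d)\setminus\{0\})$, with $F(0)=0$, and a solution $u\in C^\infty(B_1)$ to \eqref{eq_single} such that
\begin{equation}\label{eq_core}
u=0\ \mbox{ in }B_1\cap\{x_d\geq0\},\qquad D^2u\neq0\ \mbox{ at every point of }B_1\cap\{x_d<0\}.
\end{equation}
The function $\omega(r):=\sup_{|M|\leq r}|DF(M)+I|$ satisfies
\[
\omega\leq\sigma\qquad\mbox{and}\qquad\int_0^1\omega(r)^p\,\frac{dr}{r}<\infty\quad\mbox{for every }p>2.
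\]
Moreover, $\partial\Omega^+(u)\cap\partial\Omega^-(u)$ has infinite $\mathcal H^{d-1}$ measure in every neighborhood of the origin.
\end{Theorem}

The third result shows that unique continuation fails in the Bellman--Isaacs class singled out in \cite{AS}, and that convexity does not restore it.

\begin{Theorem}[Dead cores for Bellman equations]\label{thm_bellman}
Let $d\geq6$ and $\sigma\in(0,1)$. There exist a compact set $\mathcal A\subset\{A\in S(d):|A-I|\leq\sigma\}$ and a function $u\in C^\infty(B_1)$ that satisfies \eqref{eq_core} and
\[
\max_{A\in\mathcal A}\big(-\tr(AD^2u)\big)=0\quad\mbox{in }B_1.
\]
\end{Theorem}

Both operators are $(1-\sigma,1+\sigma)$-elliptic. With $F_1=F_2=F$ and $\sigma$ small, they meet all the structural hypotheses of \cite{PS}. Hence those hypotheses do not make the zero set an interface.

Our examples are built on the mechanism of Pli\'s \cite{Plis} and Miller \cite{Miller}, in which a solution passes through waves of increasing frequency; see \cite{KLP} for a recent account and \cite{Lu} for an adaptation to Monge--Amp\`ere equations. In the linear constructions the coefficients depend on the point, and this is what creates, amplifies and removes each wave. Equation \eqref{eq_single} sees only the Hessian. As in the work of Nadirashvili and Vl\u adu\c t \cite{NV}, we choose $u$ first and build $F$ around its Hessians.

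The new point is to tilt the waves so that, for Diophantine reasons, the matrix $D^2u(x)$ determines the point $x$ where needed. This is badly conditioned, but it suffices to create or remove a wave of tiny amplitude. Amplification does not use the position. In Theorem \ref{thm_core} it is governed by the size of the Hessian. In Theorem \ref{thm_bellman} it is governed by the direction of the Hessian: five families of waves overtake one another cyclically, as in the heteroclinic cycles of \cite{GH}.

Theorem \ref{thm_reg} rests on a Carleman estimate with a convexified weight, a classical device (see \cite{KT}). We tie the convexity of the weight to the decay of $u$ and iterate. A square-integrability condition also governs the abstract uniqueness theory of Agmon and Nirenberg \cite{AN}. The bound on $\Sigma(u)$ uses a covering argument in the spirit of \cite{HHL}.

Section \ref{sec_prelim} contains the assumptions and an extension lemma. Theorems \ref{thm_reg}, \ref{thm_core} and \ref{thm_bellman} are proved in Sections \ref{sec_reg}, \ref{sec_core} and \ref{sec_bellman}, which are independent of one another.

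\section{Preliminaries}\label{sec_prelim}

We use the Frobenius norm on $S(d)$ and regard $DF(M)$ as a matrix. We write $a\approx b$ when $a/b$ lies between two positive constants. The sign convention is that of \cite{PS}, so the model operator is $-\tr M$.

\begin{Assumption}[Uniform ellipticity]\label{a_ell}
For $i=1,2$ and all $M,P\in S(d)$ with $P\geq0$, we have $\lambda\tr P\leq F_i(M)-F_i(M+P)\leq\Lambda\tr P$, where $0<\lambda\leq\Lambda$.
\end{Assumption}

\begin{Assumption}[Closeness to the Laplacian]\label{a_close}
There is a nondecreasing function $\omega:[0,\infty)\to[0,\sigma]$ such that $|F_i(M)+\tr M|\leq\omega(|M|)|M|$ for $i=1,2$ and all $M\in S(d)$.
\end{Assumption}

\begin{Assumption}[Square-Dini condition]\label{a_dini}
We have $\int_0^1\omega(r)^2\,dr/r<\infty$.
\end{Assumption}

A linear change of variables replaces the Laplacian by any elliptic operator with constant coefficients.

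\begin{Definition}
A strong solution to \eqref{eq_main} is a function $u\in W^{2,2d}_{\rm loc}(\Omega)$ satisfying the equation almost everywhere. It vanishes to infinite order at $x_0$ if $\sup_{B_r(x_0)}|u|=O(r^k)$ as $r\to0$, for every $k$.
\end{Definition}

If $\sigma$ is small in terms of $d,\lambda,\Lambda$, then \cite[Theorem 2]{PS} provides strong solutions for all continuous boundary data, in bounded domains with a uniform exterior cone condition. Since $D^2u=0$ a.e.\ in $\{u=0\}$, (A\ref{a_close}) implies that every strong solution satisfies
\begin{equation}\label{eq_ineq}
|\Delta u|\leq\omega(|D^2u|)\,|D^2u|\quad\mbox{a.e.\ in }\Omega.
\end{equation}
Both \eqref{eq_single} and \eqref{eq_ineq} are invariant under $u\mapsto\rho^{-2}u(\rho\,\cdot)$.

A function $v\in W^{2,2d}_{\rm loc}(B_R)$ with $|\Delta v|\leq\sigma_1|D^2v|$ solves a linear equation whose coefficient matrix is within $\sigma_1$ of $I$. We fix $\sigma_1=\sigma_1(d)<1$ so small that the Calder\'on--Zygmund estimates apply. Then $v$ obeys the strong maximum principle, and
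\begin{equation}\label{eq_int}
\|v\|_{C^{1,1/2}(\overline B_\rho)}+\|v\|_{W^{2,2d}(B_\rho)}\leq C(d,\rho,R)\|v\|_{L^2(B_R)}\qquad(\rho<R);
\end{equation}
see \cite[Theorems 9.6 and 9.20, and the proof of Theorem 9.11]{GT}.

We also fix a smooth nondecreasing $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,-1]$ and $\chi(\tau)+\chi(-\tau)=1$. Its primitive $g(\tau):=\int_{-\infty}^\tau\chi$ vanishes for $\tau\leq-1$, equals $\tau$ for $\tau\geq1$, and satisfies $g(\tau)-g(-\tau)=\tau$.

The next lemma will turn an error depending on the point into a function of the Hessian.

\begin{Lemma}[Extension]\label{lem_ext}
Let $U\subset\R^d$ be open, let $R\geq2$, and let $\Gamma:U\to\R^m$ be smooth, with
\[
\|\Gamma\|_{C^3(U)}\leq R,\qquad|\Gamma(X)-\Gamma(X')|\geq R^{-1}|X-X'|\quad(X,X'\in U).
\]
Let $f\in C^2_c(U)$ have support at distance at least $1/R$ from $\partial U$. Then there is $G\in C^2_c(\R^m)$, supported within distance $1/R$ of $\Gamma(\supp f)$, such that
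\[
G\circ\Gamma=f\ \mbox{ in }U,\qquad\|G\|_{C^2}\leq C(d,m)R^{C_0}\|f\|_{C^2}.
\]
Here $C_0\geq1$ is an absolute constant. If $f$ is smooth, so is $G$.
\end{Lemma}

\begin{proof}
Set $r:=cR^{-5}$, with $c=c(d,m)$ small, and let $T$ be the open $r$-neighborhood of $\Gamma(\supp f)$. Given $z\in T$, pick $X_0\in\supp f$ with $|z-\Gamma(X_0)|<r$, and put $\psi_z:=|z-\Gamma|^2$. Outside $B_{2Rr}(X_0)\Subset U$ we have $\psi_z>r^2>\psi_z(X_0)$. Inside this ball $|z-\Gamma|\leq CR^2r$, so
\[
D^2\psi_z\geq(2R^{-2}-CR^3r)I\geq R^{-2}I.
\]
Hence $\psi_z$ has a unique minimum point $\Pi(z)$ in $U$. By the implicit function theorem $\Pi$ is smooth in $T$, and its first two derivatives are bounded by a constant times a fixed power of $R$. Define
\[
G(z):=f(\Pi(z))\,\chi\big(1-8r^{-2}\psi_z(\Pi(z))\big).
\]
If $G(z)\neq0$, then $z$ is within $r/2$ of $\Gamma(\supp f)$, so $G$ extends by zero to $\R^m$. The bound follows from the chain rule. If $\Gamma(X)\in T$, then $\Pi(\Gamma(X))=X$ and $G(\Gamma(X))=f(X)$. Otherwise both sides vanish.
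\end{proof}

\section{Regularity of the free boundary}\label{sec_reg}

The proof of Theorem \ref{thm_reg} uses only \eqref{eq_ineq} and (A\ref{a_dini}), and we assume $\sigma\leq\sigma_1$ throughout. We write $t=-\log|x|$ and $\|w\|^2:=\int_{B_1}|w|^2|x|^{-d}dx$.

\begin{Lemma}[Carleman estimate]\label{lem_carl}
Let $\varepsilon:[0,\infty)\to(0,1]$ be Lipschitz, with $-\varepsilon/8\leq\varepsilon'\leq0$ and $\int_0^\infty\varepsilon^2\leq1/4$. For $n\geq1$ define $\phi$ and $\psi$ by
\[
\phi(0)=0,\quad\phi'(0)=\tfrac54n,\quad\phi''(t)=n^2\varepsilon(nt)^2,\quad e^{\psi(t)}=\varepsilon(nt)e^{\phi(t)}.
\]
Then $\frac54n\leq\phi'\leq\frac32n$ and $\psi'\geq\frac98n$. Moreover, there is $C_*=C_*(d)$ such that
\begin{equation}\label{eq_carl}
\|e^\psi|x|^2D^2v\|+\|e^\psi v\|\leq C_*\|e^\phi|x|^2\Delta v\|
\end{equation}
for all $v\in W^{2,2}$ with compact support in $B_1\setminus\{0\}$.
\end{Lemma}

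\begin{proof}
The bounds on $\phi'$ and $\psi'$ are immediate. Let $v_k(t)$ and $f_k(t)$ be the coefficients of $v$ and $|x|^2\Delta v$ along a spherical harmonic of degree $k$. Then
\[
y'+ky=f_k,\qquad\mbox{where}\quad y:=v_k'-(k+d-2)v_k.
\]
For $Y:=e^\phi y$ we have $e^\phi f_k=Y'+(k-\phi')Y$. We square and integrate the cross term by parts. Since $\varepsilon\leq1$ and $(k-\phi')^2+n^2\geq c(k+n)^2$, we get
\[
\int e^{2\phi}f_k^2\,dt\geq\int\big((k-\phi')^2+\phi''\big)Y^2\,dt\geq c(k+n)^2\int e^{2\psi}y^2\,dt.
\]
Another integration by parts gives
\[
-\int e^{2\psi}yv_k\,dt=\int(\psi'+k+d-2)e^{2\psi}v_k^2\,dt\geq(k+n)\int e^{2\psi}v_k^2\,dt.
\]
Expressing $v_k'$ and $v_k''$ through $y$, $v_k$ and $f_k$, we conclude that
\[
\int e^{2\psi}\big((k+n)^4v_k^2+(k+n)^2(v_k')^2+(v_k'')^2\big)dt\leq C\int e^{2\phi}f_k^2\,dt.
\]
Summing over an orthonormal basis of spherical harmonics yields \eqref{eq_carl}.
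\end{proof}

\begin{Proposition}\label{prop_suc}
If $u\in W^{2,2d}_{\rm loc}$ satisfies \eqref{eq_ineq} and vanishes to infinite order at $0$, then $u=0$ near $0$.
\end{Proposition}

\begin{proof}
\noindent{\bf Step 1 - }We choose the weight. For $\mu_0>0$ let $w(s):=\omega(\mu_0e^{-s/4})$, and let $\tilde w$ solve $\tilde w'=(w-\tilde w)/8$ with $\tilde w(0)=w(0)+\mu_0$. Since $w$ is nonincreasing, $\tilde w>w$, and so $-\tilde w/8\leq\tilde w'\leq0$. By Young's inequality,
\[
\|\tilde w\|_{L^2(0,\infty)}\leq2\tilde w(0)+\|w\|_{L^2(0,\infty)}=2\tilde w(0)+2\Big(\int_0^{\mu_0}\omega(r)^2\frac{dr}r\Big)^{1/2},
\]
which tends to zero with $\mu_0$. We fix $\mu_0$ so small that $\varepsilon:=2C_*\tilde w$ is admissible in Lemma \ref{lem_carl}. Constants now depend only on $d$ and $\omega$.

\medskip

\noindent{\bf Step 2 - }We claim there is $n_0$ such that, for $n\geq n_0$ and $u$ as in the statement, defined in $B_1$,
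\begin{equation}\label{eq_improve}
|u|\leq|x|^n\ \mbox{ in }B_1\quad\Longrightarrow\quad|u|\leq n^{d+4}|x|^{9n/8}\ \mbox{ in }B_1.
\end{equation}
For $t\geq1/n$, apply the rescaled form of \eqref{eq_int} in the ball $B_{|x|/(2n)}(x)$, where $|u|\leq C|x|^n$. After a covering argument we obtain
\begin{equation}\label{eq_L4}
|Du|\leq Cn|x|^{n-1}\ \mbox{ for }t\geq1/n,\qquad\int_{\{t\geq1/n\}}|x|^{8-4n}|D^2u|^4dx\leq Cn^8.
\end{equation}
Let $v:=\chi(2nt-3)u$, which vanishes for $t\leq1/n$ and equals $u$ for $t\geq2/n$. Because $u$ vanishes to infinite order, \eqref{eq_int} shows that all terms in \eqref{eq_carl} are finite for this $v$. Cutting off near the origin and passing to the limit, we see that \eqref{eq_carl} holds for it.

The shell $\{1/n\leq t\leq2/n\}$ contributes at most $Cn^2$ to the right-hand side. For $t\geq2/n$ we set $\mu:=\mu_0|x|^{n/4}$ and distinguish whether or not $|D^2u|\leq\mu$. This gives
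\[
|\Delta u|\leq\omega(\mu)|D^2u|+\frac{|D^2u|^2}{\mu}\leq\frac{\varepsilon(nt)}{2C_*}|D^2u|+\frac{|D^2u|^2}{\mu}.
\]
The first term is absorbed by the left-hand side of \eqref{eq_carl}. Since $e^\phi\leq|x|^{-3n/2}$, the square of the contribution of the second is at most
\[
C\int_{\{t\geq2/n\}}|x|^{4-d-7n/2}|D^2u|^4dx\leq Cn^8,
\]
by \eqref{eq_L4}, provided $n\geq2d+8$. Thus $\||x|^{-9n/8}v\|\leq Cn^4$. A further use of \eqref{eq_int} in the same balls gives $|u|\leq Cn^{4+d/2}|x|^{9n/8}$ for $t\geq3/n$. For $t\leq3/n$ this bound is trivial, and \eqref{eq_improve} follows.

\medskip

\noindent{\bf Step 3 - }After rescaling, $|u|\leq|x|^{n_0}$ in $B_1$. Define
\[
n_k:=(9/8)^kn_0,\qquad R_0:=1,\qquad R_{k+1}:=R_k\,n_k^{-(d+4)/(n_{k+1}-2)}.
\]
By \eqref{eq_improve} and induction, $R_k^{-2}|u(R_kx)|\leq|x|^{n_k}$ in $B_1$. As $\sum n_k^{-1}\log n_k<\infty$, the radii $R_k$ decrease to some $R_\infty>0$. Letting $k\to\infty$, we find $u=0$ in $B_{R_\infty}$.
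\end{proof}

We turn to the points of finite order. Let $\cO$ be the set of all $v\in C^1(\overline B_1)$ such that:
\begin{enumerate}
\item[(i)] $\Sigma(v)$ is covered by finitely many open balls with radii $\rho_i\in2^{-\mathbb N}$ satisfying $\sum(2\rho_i)^{d-2+\kappa}\leq1/2$;
\item[(ii)] $v$ does not vanish identically in any ball of radius $1/2$ contained in $B_1$.
\end{enumerate}
This set is open in $C^1(\overline B_1)$. It contains every nonzero function $H$ harmonic in $B_2$, because $H$ is analytic and $\Sigma(H)$ has dimension at most $d-2$. We denote by $h_v(r)^2$ the mean of $v^2$ over $B_r$.

\begin{Lemma}[Propagation of doubling]\label{lem_doub}
For each integer $m\geq3$ there is $\theta_m\in(0,1)$, depending also on $d$ and $\kappa$, with the following property. If $v\in W^{2,2d}_{\rm loc}(B_2)$ satisfies $|\Delta v|\leq\sigma_1|D^2v|$ and
\[
h_v(1)=1,\qquad h_v(2)\leq2^{m+1/2},\qquad\|\Delta v\|_{L^1(B_{2-\theta_m})}\leq\theta_m,
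\]
then $v\in\cO$ and $h_v(1)\leq2^{m+1/2}h_v(1/2)$.
\end{Lemma}

\begin{proof}
Otherwise, by \eqref{eq_int}, a sequence of counterexamples converges in $C^1_{\rm loc}(B_2)$ to a harmonic function $H$ with $h_H(1)=1$ and $h_H(2)\leq2^{m+1/2}$. Since $H\in\cO$, it is the second conclusion that fails, so $h_H(1/2)\leq2^{-m-1/2}$. Write $h_H(r)^2=\sum_kc_kr^{2k}$, with $c_k\geq0$ and $\sum c_k=1$. Then
\[
\sum_kc_k\big(4^{k-m-1/2}+4^{m+1/2-k}\big)\leq2.
\]
This is impossible, because each bracket is at least $5/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_reg}]
\noindent{\bf Step 1 - }Suppose $u$ does not vanish to infinite order at $x_0$. Put $h(r):=h_{u(x_0+\cdot)}(r)>0$ and $u_{x_0,r}:=u(x_0+r\,\cdot)/h(r)$, for dyadic $r$ with $B_{2r}(x_0)\Subset\Omega$. We claim that $u_{x_0,r}\in\cO$ for all small such $r$.

Assume first that $h(2r)\leq2^{7/2}h(r)$ for some $r$. By \eqref{eq_ineq} and \eqref{eq_int}, we have $\|\Delta u_{x_0,r}\|_{L^1(B_{2-\theta_3})}\leq C\sigma\leq\theta_3$ if $\sigma_0$ is small. Lemma \ref{lem_doub} then gives $u_{x_0,r}\in\cO$ and the same doubling inequality at $r/2$. The claim follows by induction.

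In the remaining case $h(r)=O(r^{7/2})$, so $a:=r^{-2}h(r)\to0$. Since the order of vanishing is finite, there is $m\geq3$ such that $h(2r)\leq2^{m+1/2}h(r)$ for arbitrarily small $r$. For such $r$, the function $v=u_{x_0,r}$ is bounded in $W^{2,2}(B_{2-\theta_m})$ independently of $r$, and
\[
|\Delta v|\leq\omega(a|D^2v|)|D^2v|\leq\omega(\sqrt a)|D^2v|+\sqrt a\,|D^2v|^2.
\]
Hence Lemma \ref{lem_doub} applies once $r$ is small, and induction proves the claim again.

\medskip

\noindent{\bf Step 2 - }By Proposition \ref{prop_suc}, the set $V$ of points where $u$ vanishes to infinite order is open. If it is neither empty nor $\Omega$, some ball in $V$ has a boundary point $x_0\in\Omega\setminus V$. Then $u_{x_0,r}$ violates (ii) for small $r$, contrary to Step 1. As $u\not\equiv0$, we conclude that $V=\emptyset$. By the strong maximum principle, $u$ therefore takes both signs near each of its zeros. The implicit function theorem gives the regularity outside $\Sigma(u)$.

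Finally, $\Sigma(u)$ is the union of the sets $\Sigma_k$ of those $x\in\Sigma(u)$ for which $u_{x,r}$ is defined and belongs to $\cO$ for all dyadic $r\leq2^{-k}$. For such $x$ and $r$, property (i) covers $\Sigma_k\cap B_r(x)$ by balls centered in $\Sigma_k$, with dyadic radii $r_i$ satisfying $\sum r_i^{d-2+\kappa}\leq\frac12r^{d-2+\kappa}$. Iterating, we obtain $\mathcal H^{d-2+\kappa}(\Sigma_k)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_single}]
We may assume $DF(0)=-I$. We use two known facts. First, if $\|u\|_{L^\infty(B_1)}$ is small enough, depending on $F$, then $u\in C^2(B_{1/2})$. This is Savin's theorem \cite{Savin}, in the form of \cite[Proposition 4.1]{ASS}. Second, if $u$ vanishes in a ball having $x_0\in\Omega$ on its boundary, then $|u(x)|\leq C|x-x_0|^{2+\alpha}$ near $x_0$, for some $\alpha>0$. This is shown in \cite[Section 3, Step 1]{AS}, using only uniform ellipticity.

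Suppose $u=o(|x-x_0|^2)$ at a point $x_0$. By the first fact and scaling, $u$ is $C^2$ near $x_0$ and $D^2u(x_0)=0$. So \eqref{eq_ineq} holds in a ball around $x_0$, with $\min(\omega,\sigma_0)$ in place of $\omega$. By the preceding proof, $u$ vanishes in that ball as soon as it vanishes to infinite order at one of its points. Consequently the set $V$ of points of infinite order is open. By the second fact, $V$ also contains every point of $\Omega$ on the boundary of a ball in $V$. Being nonempty, it equals $\Omega$.
\end{proof}

\section{Existence of dead cores}\label{sec_core}

We first take $d=3$ and write $X=(x,t)\in\R^2\times\R$. Let $K:=4C_0+3$, with $C_0$ from Lemma \ref{lem_ext}. Indices run over $j\geq J-2$, and $J$ is enlarged whenever necessary. Constants do not depend on $j$ or $J$.

Set $N_j:=j^3$. Define $t_j\uparrow0$ and $r_j\downarrow0$ by $r_J=1$ and
\[
t_{j+1}-t_j=\frac{2K\log N_j}{N_{j+1}-N_j}\approx\frac{\log j}{j^2},\qquad\log\frac{r_j}{r_{j+1}}=\frac{N_j+N_{j+1}}2(t_{j+1}-t_j)\approx j\log j.
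\]
We work in the cylinder $\cC:=\{|x|<2,\ \frac12(t_{J-1}+t_J)<t<0\}$, and put $\tau_j:=N_j(t-t_j)$.

Let $\xi_{j,1},\xi_{j,2}$ be the vectors $(2,1)/\sqrt5$, $(2,-1)/\sqrt5$ for even $j$, and $(1,2)/\sqrt5$, $(-1,2)/\sqrt5$ for odd $j$. There is a unique diagonal matrix $A_j\in S(2)$ with
\[
N_j^2\,\xi_{j,k}^TA_j\xi_{j,k}=N_{j+1}^2,\qquad N_{j+1}^2\,\xi_{j+1,k}^TA_j\xi_{j+1,k}=N_j^2\qquad(k=1,2),
\]
and $A_j=I+O(1/j)$. Put $L_j(M):=-\tr(\operatorname{diag}(A_j,1)M)$. For this operator, the waves of frequency $N_{j+1}$ decay more slowly than those of frequency $N_j$.

With $\beta:=(1,\sqrt2)$, define
\begin{gather*}
\zeta_{j,1}:=\ii N_j\xi_{j,1},\qquad\zeta_{j,2}:=\ii N_j\xi_{j,2}+\beta,\\
\mu_{j,k}(t):=\Big(-\zeta_{j,k}^T\big[(1-\chi(\tau_j))A_{j-1}+\chi(\tau_j)A_j\big]\zeta_{j,k}\Big)^{1/2},
\end{gather*}
using the principal root. The rate $\mu_{j,1}$ is real. It equals $N_{j-1}$ for $\tau_j\leq-1$ and $N_{j+1}$ for $\tau_j\geq1$. Also, $\mu_{j,2}=\mu_{j,1}+O(1)$. Let $c_1:=1$, let $c_2>0$ be a small absolute constant, and set
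\begin{gather*}
z_{j,k}:=c_kr_j\exp\Big(\zeta_{j,k}\cdot x-\int_{t_j}^t\mu_{j,k}\Big),\qquad P_j:=N_j^{-2}\re(z_{j,1}+z_{j,2}),\\
u:=\sum_{j\geq J-1}\chi(\tau_{j-1})\big(1-\chi(\tau_{j+1})\big)P_j.
\end{gather*}
Write $a_j(t):=|z_{j,1}|$, and note that $|z_{j,2}|\approx c_2a_j$ in $\cC$. By construction,
\begin{equation}\label{eq_lin}
L_{j-1}(D^2P_j)=0\ \mbox{ for }\tau_j\leq-1,\qquad L_j(D^2P_j)=0\ \mbox{ for }\tau_j\geq1.
\end{equation}
Differentiation gives
\begin{equation}\label{eq_H}
D^2P_j=\re\sum_{k=1}^2z_{j,k}H_{j,k}(\tau_j),\qquad H_{j,k}=(\ii\xi_{j,k},-1)^{\otimes2}+O(1/j).
\end{equation}
The $O(1/j)$ bound holds for all derivatives in $\tau_j$, and $H_{j,k}$ is constant on $(-\infty,-1]$ and on $[1,\infty)$. If $\xi,\xi'$ are linearly independent unit vectors, the real-linear map
\begin{equation}\label{eq_inj}
\Cx^2\ni(z,z')\mapsto\re\big(z(\ii\xi,-1)^{\otimes2}+z'(\ii\xi',-1)^{\otimes2}\big)
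\end{equation}
takes values in the trace-free matrices and is injective. Indeed, its $xx$ block is $-\re z\,\xi^{\otimes2}-\re z'\,\xi'^{\otimes2}$, and its $xt$ block is $\im z\,\xi+\im z'\,\xi'$.

\begin{Lemma}[Size of the Hessian]\label{lem_size}
Let $l_j(M):=\log(|M|/r_j)$ and $j\geq J$. There is a constant $C_1$ such that, in $\{|\tau_j|\leq j\}$,
\begin{equation}\label{eq_size}
|l_j(D^2u)+\tau_j|\leq C_1,\quad|l_j(D^2P_j)+\tau_j|\leq C_1,\quad|D^m(u-P_j)|\leq C(m)N_j^{m-2-K}a_j.
\end{equation}
Moreover, $l_j(D^2u)\leq C_1-j$ for $\tau_j\geq j$, and $l_j(D^2u)\geq j-C_1$ for $\tau_j\leq-j$. The Hessian of $u$ never vanishes in $\cC$, and $u$ extends smoothly by zero to $t\geq0$.
\end{Lemma}

\begin{proof}
The choice of $t_j$ and $r_j$ gives $a_{j\pm1}(t_j)\approx N_j^{-K}r_j$. The decay rates of $a_{j-1},a_j,a_{j+1}$ are all $N_j(1+O(1/j))$. Therefore $a_j\approx r_je^{-\tau_j}$ and $a_{j\pm1}\approx N_j^{-K}a_j$ for $|\tau_j|\leq j$. This proves the last bound in \eqref{eq_size}.

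Let $a:=\max(a_j,a_{j+1})$ on $[t_j,t_{j+1}]$. This function is continuous and decreasing. Between the slabs $\{|\tau_j|\leq1\}$ and $\{|\tau_{j+1}|\leq1\}$ we have $u=P_j+P_{j+1}$. We apply \eqref{eq_H} and \eqref{eq_inj} to $z_{j,1}$ and $z_{j+1,1}$. The remaining terms are $O((c_2+1/j)a)$, so $|D^2u|\approx a$ throughout $\cC$ if $c_2$ is small. Likewise $|D^2P_j|\approx a_j$. The assertions on $l_j$ follow. Finally, $|D^mu|\leq C(m)N_j^mr_j$ on $[t_j,t_{j+1}]$, and this tends to zero as $j\to\infty$.
\end{proof}

Set $U_j:=\{|x|<2,\ |\tau_j|<4C_1+4\}$ and $Z^j:=r_j^{-1}(z_{j,1},z_{j,2})$.

\begin{Proposition}[An approximate equation]\label{prop_approx}
There is $F^0\in C^\infty(S(3)\setminus\{0\})$, continuous and equal to zero at $0$, such that
\[
|DF^0+I|\leq C/J\ \mbox{ for }M\neq0,\qquad|DF^0+I|\leq C/j\ \mbox{ for }0<|M|\leq r_j.
\]
The function $f:=F^0(D^2u)$ vanishes in $\cC$ outside the slabs $\{|\tau_j|\leq2C_1+2\}$, $j\geq J$, and $\|f/r_j\|_{C^2(U_j)}\leq CN_j^{2-K}$.
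\end{Proposition}

\begin{proof}
Let $h$ be a smooth, positive, $1$-homogeneous function on $\Cx^2\setminus\{0\}$, equal to $|Z_1|$ where $|Z_2|\leq|Z_1|$. Let $T_j(Z)$ be the value of $\tau_j$ at the unique time $t\in\R$ with $a_j(t)=r_jh(Z)$. Define
\[
\cM_j(Z):=\re\sum_{k=1}^2Z_kH_{j,k}(T_j(Z)),\qquad\mbox{so that}\quad D^2P_j=r_j\cM_j(Z^j)\ \mbox{ in }\cC.
\]
The map $\cM_j$ is linear near zero and near infinity. By \eqref{eq_H}, it differs from the map \eqref{eq_inj} associated with $\xi_{j,1},\xi_{j,2}$ by a smooth map whose derivatives of positive order are all $O(1/j)$. Let $Q_j$ be a linear left inverse of that map \eqref{eq_inj}, depending only on the parity of $j$. Then $Q_j\cM_j$ is a smooth bi-Lipschitz diffeomorphism of $\Cx^2$. Put
\[
\tilde L_j(M):=-\tr M+r_j\tr\cM_j\big((Q_j\cM_j)^{-1}(Q_jM/r_j)\big).
\]
We have $\tilde L_j(D^2P_j)=0$ and $\tilde L_j(0)=0$. Since \eqref{eq_inj} is trace-free, also $|D\tilde L_j+I|\leq C/j$.

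For $j\geq J$, let $F^0:=\tilde L_j$ where $|l_j|\leq C_1+1$. Let $F^0:=L_j$ where $l_j\leq-C_1-2$ and $l_{j+1}\geq C_1+2$, and let $F^0:=L_{J-1}$ where $l_J\geq C_1+2$. In each remaining shell take a convex combination of the two adjacent operators, weighted by a fixed smooth cutoff in $l_j$. These operators differ by $O(|M|/j)$, so the gradient bounds hold. The rescaled operators $F^0(r_j\,\cdot)/r_j$ are uniformly bounded in $C^3$ on each fixed annulus.

If $\tau_j\geq2C_1+2$ and $\tau_{j+1}\leq-2C_1-2$, then Lemma \ref{lem_size} and \eqref{eq_lin} give $f=L_j(D^2P_j+D^2P_{j+1})=0$. Next, $F^0(D^2P_j)=0$ in $U_j$. Indeed, $L_j$ enters only if $l_j(D^2P_j)<-C_1-1$, which forces $\tau_j>1$, and similarly for $L_{j-1}$. The estimate for $f$ now follows from the last bound in \eqref{eq_size}.
\end{proof}

\begin{Lemma}[The Hessian determines the point]\label{lem_embed}
The map $\Gamma_j:=D^2u/r_j$ satisfies $|\Gamma_j(X)-\Gamma_j(X')|\geq cN_j^{-2}|X-X'|$ in $U_j$.
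\end{Lemma}

\begin{proof}
By \eqref{eq_size}, the map $\Gamma_j-\cM_j(Z^j)$ has Lipschitz constant $O(N_j^{1-K})$ in the convex set $U_j$. It is thus enough to prove the inequality for $Z^j$. Let $X-X'=(y,s)$ and $\delta:=|Z^j(X)-Z^j(X')|$. Both components of $Z^j$ have modulus $\approx1$ in $U_j$. Comparing the moduli of the first components gives $N_j|s|\leq C\delta$. Comparing next the moduli of the second components, and both arguments, we get
\[
|\beta\cdot y|\leq C\delta,\qquad\operatorname{dist}(N_j\,\xi_{j,k}\cdot y,\,2\pi\mathbb Z)\leq C\delta\quad(k=1,2).
\]
Hence $y=\frac{\sqrt5\pi}{2N_j}(m+O(\delta))$ for some $m\in\mathbb Z^2$ with $|m|\leq CN_j$. If $m=0$, then $|X-X'|\leq C\delta$. Otherwise $|m_1^2-2m_2^2|\geq1$, so $|\beta\cdot m|\geq c/N_j$ and $\delta\geq cN_j^{-2}$. Since $|X-X'|\leq C$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_core}]
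Fix $\vartheta\in C_c^\infty(\{|x|<3/2\})$ with $\vartheta=1$ for $|x|\leq1$. Apply Lemma \ref{lem_ext} in $U_j$ to $\Gamma_j$ and $\vartheta f/r_j$, with $R=N_j^4$. We obtain smooth functions $G_j$ with
\[
G_j\circ\Gamma_j=\vartheta f/r_j\ \mbox{ in }U_j,\qquad\|G_j\|_{C^2}\leq CN_j^{4C_0+2-K}=C/N_j.
\]
By Lemma \ref{lem_size}, $G_j(M/r_j)$ vanishes unless $|l_j(M)|\leq3C_1+3$, whereas $|l_j(D^2u)|\geq3C_1+4$ in $\cC\setminus U_j$. Therefore
\[
F(M):=F^0(M)-\sum_{j\geq J}r_jG_j(M/r_j)
\]
satisfies $F(D^2u)=0$ in $\cC\cap\{|x|<1\}$, and trivially for $t\geq0$. The terms of the sum have disjoint supports, so $F$ is smooth away from zero and obeys the same gradient bounds as $F^0$. In particular $F\in C^1$, and $\omega\leq\sigma$ for large $J$. For $p>2$,
\[
\int_0^1\omega(r)^p\frac{dr}r\leq C^p\sum_{j\geq J}j^{-p}\log\frac{r_j}{r_{j+1}}\leq C^{p+1}\sum_{j\geq J}j^{1-p}\log j<\infty.
\]

In $\{|\tau_j|\leq j\}$ we have $u=N_j^{-2}a_j\big(\cos(N_j\xi_{j,1}\cdot x)+O(c_2+N_j^{-K})\big)$. Fix $\rho\in(0,1)$. For large $j$, each line in this slab that is parallel to $(\xi_{j,1},0)$ and meets $\{|x|<\rho/2\}$ contains at least $c\rho N_j$ zeros with $|x|<\rho$. The slab has thickness $2j/N_j$, so these zeros form a set of $\mathcal H^2$ measure at least $c\rho^2j$. They lie on both $\partial\Omega^+(u)$ and $\partial\Omega^-(u)$, by the strong maximum principle and because $D^2u\neq0$. Letting $j\to\infty$ proves the assertion on the measure. We finish the case $d=3$ by replacing $u$ with $\rho^{-2}u(\rho\,\cdot)$, where $\rho=|t_J|$.

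For $d>3$ we let $u$ depend only on the last three variables. With $M'$ the corresponding block of $M$, we use the operator
\[
-\tr M+\chi\big(4|M'|/|M|-2\big)\big(F(M')+\tr M'\big).
\]
It has the same properties, with $\omega$ multiplied by at most a constant.
\end{proof}

\section{Dead cores for Bellman equations}\label{sec_bellman}

A homogeneous operator cannot use the size of the Hessian, so all the information must now be carried by its direction. It suffices to treat $d=6$. We write $X=(x,t)\in\R^5\times\R$. The coordinates of $x\in\R^5$ and of $Z\in\Cx^5$ are indexed modulo $5$, and $\equiv$ denotes congruence modulo $5$. For $Z\neq0$ we put $\hat Z:=Z/|Z|$. Norms of positively homogeneous functions on $\Cx^5$ are taken on the unit sphere.

Let $K:=13C_0+2$ and $\eta:=\sigma/2$. We choose first a large integer $q\geq4$ and then a large $J$. Set
\[
b:=2^{1/q}=:1+\varepsilon,\qquad N_j:=b^j,\qquad\delta_j:=10^{-4j},\qquad\ell_j(x):=x_j+x_{j+2}.
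\]
Constants $C,c$ may depend on $q$, but not on $j$ or $J$. The constants in $O(\varepsilon)$ do not depend on $q$ either. Define $t_j\uparrow0$ by $t_{j+1}-t_j=j/(\varepsilon N_j)$ for $j\geq1$, and let
\[
\cC:=\{|x|<2,\ \tfrac12(t_{J-1}+t_J)<t<0\},\qquad\tau_j:=\varepsilon N_j\big(t-t_j+\delta_j\ell_j(x)\big).
\]
In $\cC$ we have
\begin{equation}\label{eq_clock}
|\tau_{j+1}-b(\tau_j-j)|\leq10^{-j}.
\end{equation}
We use the following subsets of $\cC$:
\begin{gather*}
W_j:=\{|\tau_j|\leq1\},\qquad U_j:=\{|\tau_j|<3\},\qquad\cL_j':=\{|\tau_j|\leq3j/5\},\\
\cL_j:=\{|\tau_j|<2j/3\},\qquad V_j:=\{\tau_{j-1}>1,\ \tau_{j+1}<-1\}.
\end{gather*}
By \eqref{eq_clock}, the layers $\cL'_j$, $j\geq J$, cover $\cC$. In $\cL_j$ we have $\tau_{j-1}\geq j/4$ and $\tau_{j+1}\leq-j/4$, so $\cL_j\subset V_j$. Only consecutive layers $\cL_j$ meet, and $W_j$ meets only $\cL_j$. In $V_j$ we have $\tau_i>1$ for all $i<j$ and $\tau_i<-1$ for all $i>j$.

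Define
\[
s:=N_1t+\sum_{j\geq1}\big(g(\tau_j)-\varepsilon N_j\delta_j\ell_j(x)\big),\qquad n:=\partial_ts,
\]
and, for $k\geq4$,
\begin{gather*}
\gamma_k:=Kg(-\tau_{k-2})+g(-\tau_{k-1})+g(\tau_k)+Kg(\tau_{k+1}),\\
z_k:=\exp(\ii N_kx_k-s-\gamma_k),\qquad\chi_k:=\chi(\tau_{k-3})\big(1-\chi(\tau_{k+2})\big).
\end{gather*}
Our solution is
\begin{equation}\label{eq_u}
u:=\sum_k\chi_kN_k^{-2}\re z_k+\eta\,n^{-2}|Z|,\qquad\mbox{where}\quad Z_l:=\sum_{k\equiv l}\chi_kz_k.
\end{equation}
The last term of $u$ is the one that will make the operator convex.

We record what these formulas say in $V_j$. There $n=N_j(1+\varepsilon\chi(\tau_j))$, and $D_xs$ is a function of $\tau_j$ of size at most $CN_j\delta_j$. We have $Z_k=z_k$ for $j-1\leq k\leq j+2$, with
\begin{equation}\label{eq_gamma}
\begin{aligned}
\gamma_{j-1}&=\tau_{j-1}+Kg(\tau_j),&\qquad\gamma_j&=g(\tau_j),\\
\gamma_{j+2}&=-\tau_{j+1}+Kg(-\tau_j),&\gamma_{j+1}&=g(-\tau_j).
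\end{aligned}
\end{equation}
In the fifth coordinate an old wave is exchanged for a new one:
\begin{equation}\label{eq_swap}
Z_{j+3}=(1-\chi(\tau_j))z_{j-2}+\chi(\tau_j)z_{j+3},\qquad\gamma_{j-2}\geq K\tau_{j-1},\quad\gamma_{j+3}\geq-K\tau_{j+1}.
\end{equation}
In particular $|Z|\approx e^{-s}$, and $|z_{j-2}|+|z_{j+3}|\leq Ce^{-Kj}|Z|$ in $W_j$. In $\cL_j$ we have $s\geq cj^2-C$ and $|D^mu|\leq C(m)N_j^me^{-s}$. Hence $u$ extends smoothly by zero to $t\geq0$.

From \eqref{eq_gamma} we read off, in $V_j$,
\begin{equation}\label{eq_read}
\begin{gathered}
\tau_j=\log\Big|\frac{Z_{j+1}}{Z_j}\Big|,\qquad\tau_{j-1}=\log\Big|\frac{Z_j}{Z_{j-1}}\Big|-(K-1)g(\tau_j),\\
\tau_{j+1}=\log\Big|\frac{Z_{j+2}}{Z_{j+1}}\Big|+(K-1)g(-\tau_j).
\end{gathered}
\end{equation}
Consider the five open cones
\[
E_l:=\big\{Z\in\Cx^5:|Z_i|<\tfrac1{10}\max(|Z_l|,|Z_{l+1}|)\mbox{ for all }i\not\equiv l,l+1\big\},
\]
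and define $E_l'$ in the same way with $\frac1{20}$. For large $J$ we have $Z(\cL_j)\subset E_j'$. Only cyclically consecutive cones meet. In $E_l\cap E_{l+1}$ the largest coordinate is $Z_{l+1}$, so that
\begin{equation}\label{eq_overlap}
\log|Z_{l+1}/Z_l|>1\quad\mbox{and}\quad\log|Z_{l+2}/Z_{l+1}|<-1\qquad\mbox{in }E_l\cap E_{l+1}.
\end{equation}

\begin{Lemma}[The direction of $Z$ determines the point]\label{lem_sep}
Let $j\geq J$, $X\in\cL_j$, $X'\in\cC$ and $\delta:=|\hat Z(X)-\hat Z(X')|$.
\begin{enumerate}
\item[{\rm(a)}] If $\delta\leq e^{-3j}$, then $|\tau_j(X)-\tau_j(X')|\leq1$.
\item[{\rm(b)}] If $X,X'\in U_j$, then $|X-X'|\leq e^{12j}\delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) We have $Z(X')\in E_j$. Also $X'\in\cL_k$ for some $k\geq J$, and so $Z(X')\in E_k$. Thus $k\equiv j$ or $k\equiv j\pm1$. If $k\equiv j+1$, then \eqref{eq_read} and \eqref{eq_overlap} give $\tau_k(X')<-1$, so $X'\in V_{k-1}$. If $k\equiv j-1$, then likewise $X'\in V_{k+1}$. In all cases, $X'\in V_i$ for some $i\equiv j$ with $i\geq J-1$.

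Suppose $\tau_j(X)\leq0$. By \eqref{eq_gamma}, the coordinates $j-1,j,j+1$ of $\hat Z(X)$ have modulus at least $ce^{-2j}$. Then \eqref{eq_read} gives
\[
|\tau_j(X)-\tau_i(X')|+|\tau_{j-1}(X)-\tau_{i-1}(X')|\leq Ce^{2j}\delta\leq Ce^{-j}.
\]
By \eqref{eq_clock}, $\tau_{i-1}-\tau_i/b$ is within $10^{1-i}$ of $i-1$, and the same holds with $j$ in place of $i$. Hence $i=j$, and (a) follows. If $\tau_j(X)\geq0$, we argue in the same way with the coordinates $j,j+1,j+2$ and the pair $\tau_j,\tau_{j+1}$.

(b) We may assume $\delta\leq e^{-3j}$. Let $X-X'=(y,\theta)$ and $\delta':=e^{2j}\delta$. In $U_j$ the four coordinates $j-1,\dots,j+2$ of $\hat Z$ have modulus at least $ce^{-2j}$. Comparing their moduli through \eqref{eq_read}, and then their arguments, we find integers $m_k$ with $|m_k|\leq CN_j$ and
\begin{gather}
|\theta+\delta_i\ell_i(y)|\leq C\delta'\qquad(i=j-1,j,j+1),\label{eq_b1}\\
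|y_k-2\pi m_k/N_k|\leq C\delta'\qquad(j-1\leq k\leq j+2).\label{eq_b2}
\end{gather}
By \eqref{eq_b1}, $|10^4\ell_{j-1}(y)-\ell_j(y)|\leq C\delta'/\delta_j$. Inserting \eqref{eq_b2}, we get
\[
|\alpha|\leq CN_j\,\delta'/\delta_j,\qquad\mbox{where}\quad\alpha:=10^4m_{j-1}b^3-m_jb^2+10^4m_{j+1}b-m_{j+2}.
\]
Suppose some $m_k$ is nonzero. Since $b$ is an algebraic integer of degree $q\geq4$, the norm of $\alpha$ in $\mathbb Q(b)$ is a nonzero integer. All conjugates of $\alpha$ are bounded by $CN_j$, so $|\alpha|\geq cN_j^{1-q}$. Therefore $\delta'/\delta_j\geq cN_j^{-q}=c\,2^{-j}$.

If instead all $m_k$ vanish, then \eqref{eq_b2} bounds four coordinates of $y$ by $C\delta'$. Then \eqref{eq_b1}, with $i=j$ and $i=j+1$, bounds $\theta$ and $y_{j+3}$ by $C\delta'/\delta_j$. In both cases
\[
|X-X'|\leq C2^j\delta'/\delta_j=C(2\cdot10^4e^2)^j\delta\leq e^{12j}\delta.\qedhere
\]
\end{proof}

Define the real-linear map $Q:S(6)\to\Cx^5$ by $(QM)_l:=-M_{ll}+\ii M_{l6}$, for $l=1,\dots,5$. Note that $|QM|\leq|M|$. We call a smooth function on $\cC$ \emph{negligible} if it vanishes outside $\bigcup_jW_j$ and its derivatives of each order $m\geq0$ are bounded by $C(m)N_j^me^{-Kj}|Z|$ in $W_j$. The symbol $\simeq$ means equality up to a negligible function.

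\begin{Proposition}[An approximate homogeneous equation]\label{prop_hom}
There are positively $1$-homogeneous maps $\cY:\Cx^5\to\Cx^5$ and $\mathcal E:\Cx^5\to\R$ such that
\[
QD^2u\simeq\cY(Z),\qquad\Delta u\simeq\mathcal E(Z),\qquad\|\cY-\mathrm{id}\|_{C^3}+\big\|\mathcal E-\eta|\cdot|\big\|_{C^3}=O(\varepsilon).
\]
\end{Proposition}

\begin{proof}
\noindent{\bf Step 1 - }Call a function $\varphi$ on $\cC$ a \emph{profile} if $\varphi=\varphi_j(\tau_j)$ in each $\cL_j$, where $\varphi_j$ is smooth, depends only on $j$ modulo $5$, is constant on $(-\infty,-1]$ and on $[1,\infty)$, and is $O(\varepsilon)$ together with each of its derivatives. We claim that every profile is a smooth $0$-homogeneous function of $Z$, with $C^3$ norm $O(\varepsilon)$.

Indeed, $\varphi_l(\log|Z_{l+1}/Z_l|)$ is smooth in $E_l$, since it is constant near the points where $Z_l$ or $Z_{l+1}$ vanishes. Consecutive layers overlap, so $\varphi_l(1)=\varphi_{l+1}(-1)$. By \eqref{eq_overlap}, these five functions agree on the intersections of the cones. We multiply the resulting function by a fixed $0$-homogeneous cutoff, supported in $\bigcup E_l$ and equal to one in $\bigcup E_l'$. The claim follows from \eqref{eq_read}.

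\medskip

\noindent{\bf Step 2 - }Set
\[
\mu_l:=1+n^{-1}\sum_{k\equiv l}\chi_k\,\partial_t\gamma_k,\qquad p_l:=n\sum_{k\equiv l}\chi_kN_k^{-1}.
\]
We have $\sum_{k\equiv l}\chi_k=1$ and $\partial_t\tau_i=\varepsilon b^{i-j}N_j$. Hence $\mu_l-1$, $p_l-1$ and $n^{-2}\partial_tn$ are profiles. Sums and products of profiles are profiles. The operator $n^{-1}\partial_t$ preserves profiles, and $n^{-1}D$ preserves negligible functions.

Each $Z_l$ is a single wave, except for $Z_{j+3}$ in $W_j$, where both waves in \eqref{eq_swap} have negligible size. Therefore, in $\cL_j$,
\[
n^{-1}\partial_tZ_l\simeq-\mu_lZ_l,\qquad n^{-1}D_xZ_l\simeq\big(\ii p_l^{-1}e_l+\delta_j\beta_{j,l}(\tau_j)\big)Z_l,
\]
and $n^{-1}D_x\tau_j=\delta_j\beta_j(\tau_j)$. Here $e_l$ is the $l$-th coordinate vector. The functions $\beta_{j,l},\beta_j$ are $\R^5$-valued, are constant on $(-\infty,-1]$ and on $[1,\infty)$, and are bounded in every $C^m$ uniformly in $j$. In particular, every $x$-derivative of $|Z|$ or of $n$ carries a factor $\delta_j$. Differentiating \eqref{eq_u}, we obtain in $\cL_j$
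\begin{equation}\label{eq_model}
\begin{split}
(QD^2u)_l&\simeq\re Z_l+\ii\,p_l\mu_l\im Z_l+\mathcal R_{j,l},\\
\Delta u&\simeq\sum_l\nu_l\re Z_l+\eta(1+P)|Z|+\mathcal R_{j,6}.
\end{split}
\end{equation}
Here $\nu_l:=p_l^2\big(\mu_l^2-n^{-2}\partial_t(n\mu_l)\big)-1$ is a profile. The term $(1+P)|Z|$ comes from $\partial_t^2(n^{-2}|Z|)$. Since
\[
n^{-1}\partial_t|Z|\simeq-|Z|\Big(1+\sum_l(\mu_l-1)|\hat Z_l|^2\Big),
\]
$P$ is a polynomial in the $|\hat Z_l|^2$ whose coefficients are profiles.

Each of the remainders $\mathcal R_{j,1},\dots,\mathcal R_{j,6}$ is a sum of a bounded number of terms $\delta_j\beta(\tau_j)h(Z)$. In these, $\beta$ is a scalar function with the properties of $\beta_j$, and $h$ belongs to a fixed finite family of smooth $1$-homogeneous functions. We substitute $\tau_j=\log|Z_{j+1}/Z_j|$ and multiply by a cutoff supported in $E_j$ and equal to one in $E_j'$. The remainders become $1$-homogeneous functions of $Z$, with $C^3$ norm at most $C\delta_j$. By Step 1, the other terms on the right of \eqref{eq_model} are $1$-homogeneous functions of $Z$ that do not depend on $j$. They are $O(\varepsilon)$-close in $C^3$ to $Z_l$ and to $\eta|Z|$, respectively.

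\medskip

\noindent{\bf Step 3 - }It remains to glue the remainders. By Lemma \ref{lem_sep}(a), the sets $\hat Z(\cL_j')$ and $\hat Z(\cC\setminus\cL_j)$ are at distance at least $e^{-3j}$. Choose a smooth $0$-homogeneous function $\theta_j$, equal to one on the first set and to zero on the second, with $\|\theta_j\|_{C^m}\leq C(m)e^{3mj}$. Put $\theta_{J-1}:=0$.

At each point of $Z(\cC)$, at most two consecutive $\theta_j$ are nonzero and one of them equals one. So $\sum_{j\geq J}\theta_j(1-\theta_{j-1})=1$ on $Z(\cC)$. Hence \eqref{eq_model} holds in all of $\cC$, with $\mathcal R_{j,l}$ replaced by $\sum_{j\geq J}\theta_j(1-\theta_{j-1})\mathcal R_{j,l}$. The $C^3$ norm of this sum is at most $C\sum_{j\geq J}(e^910^{-4})^j$. As $e^9<10^4$, it is less than $\varepsilon$ for large $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_bellman}]
For small $\varepsilon$, the map $\cY$ is a $C^3$ diffeomorphism of $\Cx^5\setminus\{0\}$, and $\hat\cY:=\cY/|\cY|$ is $2$-bi-Lipschitz on the unit sphere. The function $\Phi^0:=\mathcal E\circ\cY^{-1}$ is $1$-homogeneous, and $\|\Phi^0-\eta|\cdot|\|_{C^3}=O(\varepsilon)$.

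Put $w:=QD^2u$. By Proposition \ref{prop_hom}, $|w|\approx|Z|$, so $D^2u\neq0$ in $\cC$. Moreover,
\[
f:=\frac{\Delta u-\Phi^0(w)}{|w|}
\]
vanishes outside $\bigcup W_j$, and $\|f\|_{C^2(U_j)}\leq CN_j^2e^{-Kj}$. The smooth map $\Gamma:=w/|w|$ equals $\hat\cY(\hat Z)$ outside $\bigcup W_j$. In the convex set $U_j$, the difference between them is at most $Ce^{-Kj}$ and has Lipschitz constant at most $CN_je^{-Kj}$. By Lemma \ref{lem_sep}(b), and since $K\geq15$, the map $\Gamma$ satisfies the hypotheses of Lemma \ref{lem_ext} in $U_j$ with $R=e^{13j}$. With a cutoff $\vartheta(x)$ as in Section \ref{sec_core}, we obtain functions $G_j$ such that
\[
G_j\circ\Gamma=\vartheta f\ \mbox{ in }U_j,\qquad\|G_j\|_{C^2}\leq CN_j^2e^{(13C_0-K)j}\leq e^{-j}.
\]

We claim that $G_j\circ\Gamma=0$ in $\cC\setminus U_j$. Let $X\in W_j$ and $X'\in\cC\setminus U_j$. Lemma \ref{lem_sep}(a) gives $|\hat Z(X)-\hat Z(X')|>e^{-3j}$. If $X'$ lies in another set $W_i$, the same lemma with the roles exchanged also gives the lower bound $e^{-3i}$. These bounds dominate the errors $Ce^{-Kj}$ and $Ce^{-Ki}$ between $\Gamma$ and $\hat\cY(\hat Z)$. Hence $|\Gamma(X)-\Gamma(X')|\geq\frac14e^{-3j}>1/R$, which proves the claim.

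Now define, for $z\in\Cx^5\setminus\{0\}$,
\[
\Phi(z):=\Phi^0(z)+|z|\sum_{j\geq J}G_j(\hat z),
\]
and let $\Phi(0):=0$. Then $\Delta u=\Phi(QD^2u)$ in $\cC\cap\{|x|<1\}$, and trivially for $t\geq0$. The function $\Phi$ is $1$-homogeneous, and $\|\Phi-\eta|\cdot|\|_{C^2}=O(\varepsilon)$. On the unit sphere, $D^2\Phi$ annihilates the radial direction and is at least $\eta-O(\varepsilon)$ in the tangential ones. For large $q$, therefore, $\Phi$ is convex and $|D\Phi|\leq2\eta$. Consequently $\Phi(z)=\max_{|z'|=1}D\Phi(z')\cdot z$, and
\[
-\tr M+\Phi(QM)=\max_{A\in\mathcal A}\big(-\tr(AM)\big),\qquad\mathcal A:=\{I-Q^*D\Phi(z'):|z'|=1\}.
\]
The set $\mathcal A$ is compact, and $|A-I|\leq2\eta=\sigma$ on it. Replacing $u$ with $\rho^{-2}u(\rho\,\cdot)$, for small $\rho$, completes the case $d=6$. For $d>6$ we add dummy variables and an identity block to each $A$.
\end{proof}

\begin{Remark}\normalfont
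The operators in Theorems \ref{thm_core} and \ref{thm_bellman} are built together with their solutions. We do not decide whether dead cores occur for the Pucci equations, for \eqref{eq_main} with two non-proportional linear operators, or for Bellman equations in dimensions three to five. Theorem \ref{thm_bellman} shows that, for $d\geq6$, a proof of unique continuation in the first two cases must use more than uniform ellipticity, homogeneity, convexity and closeness to the Laplacian.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{AN} S. Agmon and L. Nirenberg. Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space. \emph{Comm. Pure Appl. Math.} 20 (1967).

\bibitem{AM} J. Andersson and H. Mikayelyan. The zero level set for a certain weak solution, with applications to the Bellman equations. \emph{Trans. Amer. Math. Soc.} 365 (2013).

\bibitem{AS} S. N. Armstrong and L. Silvestre. Unique continuation for fully nonlinear elliptic equations. \emph{Math. Res. Lett.} 18 (2011); arXiv:1102.1673.

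\bibitem{ASS} S. N. Armstrong, L. Silvestre and C. K. Smart. Partial regularity of solutions of fully nonlinear, uniformly elliptic equations. \emph{Comm. Pure Appl. Math.} 65 (2012); arXiv:1103.3677.

\bibitem{BN} L. Bers and L. Nirenberg. On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications. In \emph{Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali, Trieste, 1954}. Cremonese, Rome, 1955.

\bibitem{CDS} L. Caffarelli, D. De Silva and O. Savin. Two-phase anisotropic free boundary problems and applications to the Bellman equation in 2D. \emph{Arch. Ration. Mech. Anal.} 228 (2018).

\bibitem{FR} X. Fern\'andez-Real. Bellman equations with sub-Lipschitz Hessians. arXiv:2607.11618.

\bibitem{GT} D. Gilbarg and N. S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, Berlin, 2001.

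\bibitem{GH} J. Guckenheimer and P. Holmes. Structurally stable heteroclinic cycles. \emph{Math. Proc. Cambridge Philos. Soc.} 103 (1988).

\bibitem{HHL} Q. Han, R. Hardt and F.-H. Lin. Geometric measure of singular sets of elliptic equations. \emph{Comm. Pure Appl. Math.} 51 (1998).

\bibitem{KLS} S. Kim, K.-A. Lee and H. Shahgholian. Nodal sets for ``broken'' quasilinear PDEs. \emph{Indiana Univ. Math. J.} 68 (2019); arXiv:1705.10910.

\bibitem{KT} H. Koch and D. Tataru. Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients. \emph{Comm. Pure Appl. Math.} 54 (2001).

\bibitem{KLP} S. Krymskii, A. Logunov and F. Pagano. Eigenfunctions with double exponential rate of localization. arXiv:2501.15354.

\bibitem{Lu} X. Lu. Sharp unique continuation for the Monge--Amp\`ere equation. arXiv:2611.30834.

\bibitem{Miller} K. Miller. Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients. \emph{Arch. Ration. Mech. Anal.} 54 (1974).

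\bibitem{NV} N. Nadirashvili and S. Vl\u adu\c t. Nonclassical solutions of fully nonlinear elliptic equations. \emph{Geom. Funct. Anal.} 17 (2007).

\bibitem{PSa} E. A. Pimentel and M. S. Santos. A fully nonlinear free transmission problem. arXiv:2010.15910.

\bibitem{PS} E. A. Pimentel and A. \'Swi\k{e}ch. Existence of solutions to a fully nonlinear free transmission problem. arXiv:2103.08974.

\bibitem{Plis} A. Pli\'s. On non-uniqueness in Cauchy problem for an elliptic second order differential equation. \emph{Bull. Acad. Polon. Sci.} 11 (1963).

\bibitem{Savin} O. Savin. Small perturbation solutions for elliptic equations. \emph{Comm. Partial Differential Equations} 32 (2007).

\bibitem{Par} \emph{Space-like strong unique continuation for fully nonlinear parabolic equations}. Preprint, arXiv:2612.08587.

\end{thebibliography}

\end{document}
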